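\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\he}{\hookrightarrow_h}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{obs}[thm]{Observation}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\inn}{Inn}
\DeclareMathOperator{\cay}{Cay}
\DeclareMathOperator{\diam}{diam}

\title[A finitely presented counterexample to a question of Genevois]{Twisted conjugacy and a finitely presented counterexample to a question of Genevois}
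\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented acylindrically hyperbolic group with two automorphisms such that every twisted conjugacy class of the first meets every twisted conjugacy class of the second. We deduce that it has no non-zero $\aut$-invariant homogeneous quasimorphism, and that its automorphism group is not acylindrically hyperbolic. This answers questions of Genevois and of Fournier-Facio and Wade. The group is the fundamental group of a finite aspherical $2$-complex.

We also show that no algorithm decides whether a finitely presented acylindrically hyperbolic group has an acylindrically hyperbolic automorphism group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An automorphism $\alpha$ of a group $G$ partitions $G$ into twisted conjugacy classes, the orbits of the maps $x\mapsto w^{\alpha}xw^{-1}$. When there are infinitely many classes for every $\alpha$, the group is said to have property $R_\infty$. Since the work of Levitt and Lustig \cite{LL}, negative curvature has been one of the main sources of this property.

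The most general results of this kind are those of Fournier-Facio, Iveson, Martino, Sgobbi and Wong \cite[Appendix B]{FIMSW}, and they are proved in three steps. First one shows that $\aut(G)$ is acylindrically hyperbolic. A theorem of Fournier-Facio and Wade \cite{FW} then provides a non-zero $\aut$-invariant homogeneous quasimorphism on $G$. Finally, this is an unbounded function which varies by a bounded amount on every twisted conjugacy class of every automorphism.

The first step is known for non-elementary hyperbolic groups, for finitely generated groups with infinitely many ends and for many relatively hyperbolic groups \cite{Gen,GH}, and the list continues to grow; see for instance \cite{SV}. Genevois \cite[Question 1.1]{Gen} asked whether $\aut(G)$ is acylindrically hyperbolic for \emph{every} finitely generated acylindrically hyperbolic group $G$, and the question is recalled in \cite{FIMSW}. Fournier-Facio and Wade \cite[Section 6.1]{FW} asked whether every such $G$ at least has an infinite-dimensional space of $\aut$-invariant homogeneous quasimorphisms.

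We show that both answers are negative, even for groups with a finite two-dimensional classifying space. The obstruction comes from twisted conjugacy itself.

\begin{restatable*}{thm}{mainthm}
\label{main}
There is an acylindrically hyperbolic group $G$, which is the fundamental group of a finite aspherical $2$-complex, and a free subgroup $Q\le \aut(G)$ of rank two with $Q\cap\inn(G)=1$, such that the following holds.

If $\alpha,\beta\in Q$ do not commute, then every $\alpha$-twisted conjugacy class of $G$ meets every $\beta$-twisted conjugacy class.
\end{restatable*}

Thus no unbounded function on $G$, whether a quasimorphism or not, has uniformly bounded variation on the twisted conjugacy classes of both $\alpha$ and $\beta$.

\begin{restatable*}{cor}{genevois}
\label{cor genevois}
The finitely presented acylindrically hyperbolic group $G$ of Theorem~\ref{main} has the following properties.
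\begin{enumerate}[(i)]
\item No non-zero homogeneous quasimorphism on $G$ is invariant under a finite index subgroup of $\aut(G)$.
\item $\aut(G)$ is not acylindrically hyperbolic.
\end{enumerate}
\end{restatable*}

Since the example is finitely presented, we also obtain a counterpart to the undecidability of property $R_\infty$ proved in \cite{FIMSW}.

\begin{restatable*}{cor}{undecidable}
\label{cor undecidable}
There is no algorithm which, given a finite presentation of an acylindrically hyperbolic group, decides whether its automorphism group is acylindrically hyperbolic. The same holds for the existence of a non-zero $\aut$-invariant homogeneous quasimorphism.
\end{restatable*}

\begin{rem}
We do not decide whether $G$ has property $R_\infty$, nor whether all finitely presented acylindrically hyperbolic groups do. Theorem~\ref{main} shows that the second statement cannot be proved by the method described above.
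\end{rem}

The closest earlier example in the literature is the free group of countably infinite rank, on which Dekimpe and Gon\c{c}alves \cite[Proposition 5.1]{DG} found an automorphism with a single twisted conjugacy class. Our construction also starts from a free group of infinite rank, and then has two stages.

In the first stage we let a free group $Q$ act on it so that the twisted conjugacy classes meet as required, while every $Q$-orbit is \emph{bounded} in a suitable word metric. This uses the non-amenability of $Q$, in the manner of the Ponzi schemes of Block and Weinberger \cite{BW}. Bounded orbits allow us to pass to a finitely generated $Q$-invariant quotient. This quotient has a second presentation, not $Q$-invariant and on infinitely many generators, which satisfies a small cancellation condition. Relators of bounded length over an infinite alphabet were used to produce finitely generated acylindrically hyperbolic groups by Minasyan and Osin \cite{MO}; see also \cite{GS}.

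The second stage, Theorem~\ref{engine}, gives a finitely presented quotient. We follow a suggestion of Rips, recorded in \cite[Section 1]{Sapir}, a variant of which is used in \cite{OS}: embed the group in a finitely presented one, and then set the new generators equal to words in the old ones. There are two difficulties. The embedding has to preserve negative curvature, and finitely many new relations have to imply all of their $Q$-translates. For the first, we cut the relators into squares, sort the squares into four families which each generate a geometrically negligible subgroup, and apply Sapir's version of Higman's theorem \cite{Sapir} only to these subgroups. For the second, we arrange that all the new generators are fixed by $Q$. They are then removed by a Dehn filling, as in \cite{PS,FS}, which refine the small cancellation theorem of Hull \cite{Hull}.

\section{Twisted Conjugacy and Presentations}

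\subsection{Transverse automorphisms}

Automorphisms act on the right, and we write $g^\alpha$ for the image of $g$ under $\alpha$.

\begin{defn}
Let $\alpha\in\aut(G)$. The $\alpha$-twisted conjugacy class, or $\alpha$-class, of $x\in G$ is $\{w^\alpha xw^{-1} : w\in G\}$. We say that $\alpha,\beta\in\aut(G)$ are \emph{transverse} if every $\alpha$-class meets every $\beta$-class.
\end{defn}

Recall that $f\colon G\to\R$ is a quasimorphism if $D(f)=\sup_{x,y}|f(xy)-f(x)-f(y)|$ is finite, and is homogeneous if it restricts to a homomorphism on each cyclic subgroup.

\begin{lemma}
\label{transverse}
Let $\alpha,\beta\in\aut(G)$ be transverse.
\begin{enumerate}[(i)]
\item If $N$ is a normal subgroup with $N^\alpha=N^\beta=N$, then the induced automorphisms of $G/N$ are transverse.
\item Every homogeneous quasimorphism invariant under $\alpha$ and $\beta$ is zero.
\item If $\alpha$ and $\beta$ are both inner, then $G$ is trivial.
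\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear. For (ii), as in \cite[Appendix B]{FIMSW}, such a quasimorphism satisfies $|f(w^\alpha xw^{-1})-f(x)|\le 2D(f)$, and likewise for $\beta$. The $\alpha$-class of any $x$ meets the $\beta$-class of $1$, so $|f(x)|\le 4D(f)$. A bounded homogeneous function is zero.

For (iii), if $w^\alpha=g^{-1}wg$ then the $\alpha$-class of $g^{-1}$ is a single point. This point lies in every $\beta$-class, so there is only one $\beta$-class. But $\beta$ also has a class which is a single point.
\end{proof}

\subsection{Groups with an action of \texorpdfstring{$Q$}{Q}}

From now on $Q$ is the free group on $\varphi,\psi$. A \emph{$Q$-group} is a group on which $Q$ acts on the right by automorphisms.

\begin{defn}
We let $A$ be the free group $Q*F(a,a')$ of rank four, on which $Q$ acts by conjugation: $g^q=q^{-1}gq$. We let $B$ be a second copy of the $Q$-group $A$, and write $b$ for the copy of $a$.
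\end{defn}

Note that $Q$ acts on $A*B$, preserving each factor, and that this action is no longer inner.

\begin{obs}
\label{free family}
The normal closure of $F(a,a')$ in $A$ is the free product of the subgroups $F(a,a')^q$, $q\in Q$. Hence the elements $(a^k)^q$, for $k\neq 0$ and $q\in Q$, are pairwise distinct, and the elements $(a^{-k}a'a^k)^q$, for $k\in\N$ and $q\in Q$, freely generate a subgroup of $A$.
\end{obs}

\subsection{Aspherical presentations}

A presentation is \emph{aspherical} if its presentation complex is. When a free group appears among the generators of a presentation, it stands for a basis. We will use the following standard facts.

\begin{obs}
\label{asph}
\
\begin{enumerate}[(i)]
\item Up to homotopy equivalence, the result of attaching $2$-cells to a complex depends only on its homotopy type and on the conjugacy classes of the attaching loops. Adding a new generator, together with a relator in which it occurs exactly once, does not change the homotopy type. An increasing union of aspherical complexes is aspherical.
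\item A graph of aspherical spaces with $\pi_1$-injective edge maps is aspherical \cite[Section 3]{SW}.
\item A $C(6)$ presentation is aspherical, provided that no relator is a proper power or is conjugate to another relator or its inverse \cite{Lyndon,CH}.
\end{enumerate}
\end{obs}

\begin{thm}[Sapir {\cite[Theorem 1.1]{Sapir}}]
\label{sapir}
A group which has an aspherical presentation with finitely many generators and a recursive set of relators embeds in a group with a finite aspherical presentation.
\end{thm}

\section{Hyperbolically Embedded Subgroups and Projections}

\subsection{Hyperbolically embedded subgroups}

We refer the reader to \cite{DGO} for a full account. Let $H\le G$, and let $X$ be a symmetric subset such that $X\cup H$ generates $G$. In the Cayley graph $\cay(G,X\sqcup H)$, an \emph{edge of the coset} $Y=gH$ is an edge with endpoints in $Y$ whose label comes from $H$. For $h,h'\in H$, let $\hat d(h,h')$ be the length of a shortest path from $h$ to $h'$ which uses no edge of the coset $H$.

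\begin{defn}
We write $H\he(G,X)$ if $\cay(G,X\sqcup H)$ is hyperbolic and $\hat d$-balls of finite radius are finite. We write $H\he G$ if this holds for some $X$.
\end{defn}

A group is acylindrically hyperbolic if and only if it has a proper infinite subgroup $H\he G$ \cite[Theorem 1.2]{Osin}. We collect the results that we need.

\begin{thm}[Dahmani--Guirardel--Osin]
\label{criteria}
Let $H\le G$.
\begin{enumerate}[(i)]
\item \cite[Theorem 4.24]{DGO} Suppose that $G=(F(X)*H)/\langle\!\langle\mathcal R\rangle\!\rangle$, where the words in $\mathcal R$ have bounded length over $X\sqcup H$ and involve only finitely many letters from $H$. If every word of length $n$ which is trivial in $G$ is a product of at most $n$ conjugates of elements of $\mathcal R^{\pm1}$, then $H\he(G,X)$.
\item \cite[Theorem 4.42]{DGO} Suppose that $G$ acts on a hyperbolic space and that $H$ acts properly, with a quasiconvex orbit $O$. Suppose that for each $\varepsilon$ there is a bound, independent of $g\notin H$, on the diameter of the set of points of $O$ within distance $\varepsilon$ of $gO$. Then $H\he G$.
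\end{enumerate}
\end{thm}

\begin{lemma}[Dahmani--Guirardel--Osin]
\label{he facts}
Let $H\he(G,X)$. There is a constant $D$ such that the following hold.
\begin{enumerate}[(i)]
\item \cite[Corollary 4.27 and Proposition 4.35]{DGO} We may add finitely many elements to $X$. If $H'\he(H,X')$, then $H'\he(G,X\cup X')$.
\item \cite[Proposition 4.14]{DGO} If one side of a geodesic $n$-gon is an edge of a coset $Y$ with label $h$, and no other side contains an edge of $Y$, then $\hat d(1,h)\le Dn$.
\item \cite[Lemma 4.21]{DGO} Every path labelled $h_0x_1h_1\cdots x_lh_l$, with $x_i\in X\setminus H$, $h_i\in H$ and $\hat d(1,h_i)>50D$, is a $(4,1)$-quasigeodesic. Moreover, for each $\varepsilon$ there is an $R$ with the following property. If two such paths have $\varepsilon$-close initial points and $\varepsilon$-close terminal points, and the first has length at least $R$, then three consecutive $H$-edges of the first lie in the same cosets, in order, as three consecutive $H$-edges of the second.
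\end{enumerate}
\end{lemma}

\begin{thm}[{\cite[Theorem 2.27]{DGO}}; Sun {\cite[Theorem 2.5]{Sun}}]
\label{filling}
Let $H\he G$. There is a finite subset of $H\setminus\{1\}$ such that the following holds for every normal subgroup $N$ of $H$ which avoids it. Let $M$ be the normal closure of $N$ in $G$. Then $H/N$ embeds in $G/M$, we have $H/N\he G/M$, and $M$ is the free product of the subgroups $tNt^{-1}$, where $t$ runs over some left transversal of $HM$ in $G$.
\end{thm}

\subsection{Projections to a free subgroup}

Let $Z\le G$ be a free subgroup with basis $z_1,z_2$ and word metric $d$. Given a map $\pi\colon G\to Z$ with $\pi(1)=1$ and $\pi(zx)=z\pi(x)$ for all $z\in Z$, and a coset $Y=gZ$, we put
\[
\pi_Y(x)=g\,\pi(g^{-1}x),\qquad d_Y(x,x')=d\big(\pi(g^{-1}x),\pi(g^{-1}x')\big).
\]
These do not depend on the choice of $g\in Y$, and $d_{hY}(hx,hx')=d_Y(x,x')$ for all $h\in G$.

\begin{defn}
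\label{projection}
Such a map $\pi$ is a \emph{projection} if there is a constant $\theta$ for which:
\begin{enumerate}[(P1)]
\item $\min\{d_Y(x,y'),d_{Y'}(x,y)\}\le\theta$ whenever $Y\ne Y'$, $y\in Y$, $y'\in Y'$ and $x\in G$;
\item for all $x,x'\in G$, only finitely many cosets $Y$ have $d_Y(x,x')>\theta$.
\end{enumerate}
We then set $\|g\|=\sup_Y d_Y(1,g)$, and call a subset of $G$ \emph{small} if $\|\cdot\|$ is bounded on it.
\end{defn}

By (P2), $\|g\|$ is finite. Clearly $\|gh\|\le\|g\|+\|h\|$ and $d_Y(x,x')\le\|x^{-1}x'\|$. The next two Lemmas are a form of the known correspondence between hyperbolically embedded subgroups and the axioms of \cite{BBF}; compare \cite[Section 4.5]{DGO}.

\begin{lemma}
\label{he to projection}
If $Z\he(G,X)$, then there is a projection $G\to Z$ for which $X$ is small.
\end{lemma}

\begin{proof}
Let $\pi(x)$ be a point of $Z$ nearest to $x$ in $\cay(G,X\sqcup Z)$, chosen $Z$-equivariantly. Let $\theta$ be the largest value of $d(1,z)$ with $\hat d(1,z)\le5D$.

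Suppose that $x$ and $x'$ are joined by a concatenation of at most two geodesics containing no edge of $Y$. We claim that $d_Y(x,x')\le\theta$. We may assume that $\pi_Y(x)\neq\pi_Y(x')$. Geodesics from $x$ to $\pi_Y(x)$ and from $x'$ to $\pi_Y(x')$ contain no edge of $Y$. Adding these, and the edge of $Y$ between $\pi_Y(x)$ and $\pi_Y(x')$, gives a polygon with at most five sides. The claim follows from Lemma~\ref{he facts}(ii).

The claim gives (P2), and shows that $\|x\|\le\theta$ for $x\in X$. For (P1), suppose by symmetry that $x$ is at least as close to $Y$ as to $Y'$. Then a geodesic from $x$ to $\pi_Y(x)$, followed if necessary by the edge of $Y$ leading to $y$, contains no edge of $Y'$. Hence $d_{Y'}(x,y)\le\theta$.
\end{proof}

\begin{lemma}
\label{projection to he}
If there is a projection $G\to Z$, then $Z\he G$.
\end{lemma}

\begin{proof}
Regard each coset as the vertex set of a copy of the Cayley tree of $Z$. Let $Y\neq Y'$ and $y\in Y$. Since $\pi_{Y'}$ is the identity on $Y'$, some $x\in Y'$ has $d_{Y'}(x,y)>\theta$. By (P1), $d_Y(x,y')\le\theta$ for all $y'\in Y'$, so $\diam\pi_Y(Y')\le2\theta$.

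Write $d^\pi_Y(Y',Y'')=\diam(\pi_Y(Y')\cup\pi_Y(Y''))$. By (P1), for three distinct cosets at most one of the three numbers of this form exceeds $5\theta$. By (P2), for given $Y',Y''$ only finitely many $Y$ have $d^\pi_Y(Y',Y'')>5\theta$.

These are the hypotheses of Bestvina--Bromberg--Fujiwara \cite[Theorems A and B]{BBF}. They provide a hyperbolic $G$-space in which the trees are embedded isometrically, equivariantly and totally geodesically, and in which the nearest point projection of one tree to another is uniformly bounded. If a point of $Z$ is within $\varepsilon$ of $gZ\neq Z$, then it is within $2\varepsilon$ of the nearest point projection of $gZ$. So Theorem~\ref{criteria}(ii) applies.
\end{proof}

\subsection{Amalgams and HNN extensions}

The advantage of projections is that they extend across splittings over arbitrary small subgroups.

\begin{lemma}
\label{extension}
Let $\pi\colon G\to Z$ be a projection. Let $\widehat G$ be an amalgam $G*_CU$ with $C$ small, or an HNN extension of $G$ whose associated subgroups $C,C'$ are small. Then $\pi$ extends to a projection $\widehat G\to Z$ for which the following hold.
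\begin{enumerate}[(i)]
\item Small subsets of $G$ remain small.
\item In the case of an amalgam, let $S\subseteq G$ be small. Then the elements $g_0u_1g_1\cdots u_lg_l$, with $g_i\in S$, $u_i\in U\setminus C$ and $g_1,\dots,g_{l-1}\notin C$, form a small set.
\item In the case of an amalgam, let $L\le G$ be a small subgroup containing $C$. Then $\langle L,U\rangle\cong L*_CU$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa$ bound $\|\cdot\|$ on $C$, and on $C'$ if it is present. Let $T$ be the Bass--Serre tree, with $\widehat G$ acting on the left, and let $o$ be the vertex with stabiliser $G$. The edges at $o$ are the $G$-translates of an edge $e$ with stabiliser $C$ and, for an HNN extension, of an edge $e'$ with stabiliser $C'$. Choose a $G$-equivariant map $\rho\colon\widehat G\to G$ which is the identity on $G$, such that for $x\notin G$ the segment $[o,xo]$ starts with $\rho(x)e$ or $\rho(x)e'$. This is possible because $G$ acts freely on $\widehat G$. Our extension is $\pi\circ\rho$.

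To a coset $Y=gZ$ of $\widehat G$ we associate the vertex $o_Y=go$. There are two basic observations.
\begin{enumerate}[(a)]
\item If $o_Y=o$, then $d_Y(x,x')=d_Y(\rho(x),\rho(x'))$, and the right hand side can be computed in $G$.
\item If $xo$ and $x'o$ lie in the same component of $T\setminus\{o_Y\}$, then $d_Y(x,x')\le\kappa$. Indeed, after translating we may assume that $o_Y=o$, and then $\rho(x)^{-1}\rho(x')$ lies in $C$ or $C'$.
\end{enumerate}

We check (P1) and (P2) with the constant $\max\{\theta,\kappa\}$. If $o_Y=o_{Y'}$, then (P1) follows from (a) after translating. Otherwise, either $xo$ and $o_{Y'}$ lie in the same component of $T\setminus\{o_Y\}$, or $xo$ and $o_Y$ lie in the same component of $T\setminus\{o_{Y'}\}$, and (P1) follows from (b). If $d_Y(x,x')>\max\{\theta,\kappa\}$, then $o_Y\in[xo,x'o]$ by (b), and each vertex of this segment accounts for finitely many such $Y$ by (a). This proves (P2). Part (i) is also immediate from (a) and (b).

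Let $x=g_0u_1g_1\cdots u_lg_l$ be as in (ii), and put $h_0=1$ and $h_i=g_0u_1\cdots g_{i-1}u_i$. The vertices of $[o,xo]$ in the orbit of $o$ are the $h_io$. If $o_Y$ is not one of these then $d_Y(1,x)\le\kappa$. If $o_Y=h_io$, then $d_Y(1,x)\le\|g_i\|+2\kappa$ by (a), since $\rho(h_i^{-1})\in C$ and $\rho(h_i^{-1}x)\in g_iC$. This proves (ii). Finally, a reduced word in $L*_CU$ is reduced in $G*_CU$, so (iii) follows from (ii).
\end{proof}

\subsection{Removing fixed generators}

The next Proposition is a variant of Hull's theorem \cite{Hull} with control of asphericity, in the spirit of \cite{PS,FS}. We include a proof because we need to know in which subgroup the new relators lie.

\begin{prop}
\label{absorb}
Let $G$ be the fundamental group of a finite aspherical $2$-complex, let $Z\he G$ be free of rank two, and let $\tau_1,\dots,\tau_m\in G\setminus Z$. Then there is a normal subgroup $M$, normally generated by elements of $\langle Z,\tau_1,\dots,\tau_m\rangle$, such that:
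\begin{enumerate}[(i)]
\item each $\tau_i$ lies in $ZM$;
\item $G/M$ is acylindrically hyperbolic;
\item $G/M$ is the fundamental group of a finite aspherical $2$-complex.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorem 2.24]{DGO}, $Z$ has hyperbolically embedded free subgroups of every finite rank. Choose one, $H$, with basis $s_1,t_1,\dots,s_{m+2},t_{m+2}$, and choose $\tau_{m+1},\tau_{m+2}\in Z\setminus H$. By Lemma~\ref{he facts}(i), $H\he(G,X)$ for some $X$ containing all the $\tau_i$. For a large integer $n$, put
\[
p_i=s_i^{\,n}\,\tau_i\,t_i^{-n},\qquad P=\langle p_1,\dots,p_{m+2}\rangle .
\]
We claim that the $p_i$ are a free basis of $P$ and that $P\he G$.

A non-empty reduced word in the $p_i$ spells a word $h_0x_1h_1\cdots x_lh_l$, in which each $x_j$ is some $\tau_i^{\pm1}$. Here $h_0$ and $h_l^{-1}$ are $n$th powers of basis elements of $H$, and every other $h_j$ has the form $s^{-n}t^n$ for distinct basis elements $s,t$. For large $n$, Lemma~\ref{he facts}(iii) applies to all these words. So $P$ is free on the $p_i$ and quasi-isometrically embedded in $\cay(G,X\sqcup H)$.

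Suppose that two points of $P$ are within $\varepsilon$ of $gP$, and are far apart in terms of $\varepsilon$. Join them by a path of the above form, and do the same for the nearby points of $gP$. By Lemma~\ref{he facts}(iii), three consecutive $H$-edges of the two paths lie in the same cosets. Let the middle ones start at $y$ and $y'$, with labels $h=s^{-n}t^n$ and $h'=s'^{-n}t'^{\,n}$. Going through the previous coset shows that $\hat d(1,y^{-1}y')\le3$, and going through the next one shows that $\hat d(1,(yh)^{-1}y'h')\le3$.

We may assume that $n$ exceeds the word length of every element in the $\hat d$-ball of radius $3$ about $1$. Then, in the Cayley tree of $yH$, the two edges of $[y,yh]$ at its midpoint also lie in $[y',y'h']$. They are labelled by different basis elements, and in $[y',y'h']$ this happens only at the midpoint. So the midpoints $ys^{-n}\in P$ and $y's'^{-n}\in gP$ coincide, and $g\in P$. The claim now follows from Theorem~\ref{criteria}(ii).

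Let $P_0=\langle p_{m+1},p_{m+2}\rangle\le Z$. Choose $w_1,\dots,w_m\in P_0$ so that the words $r_i=p_i^{-1}w_i$ are very long and satisfy $C'(1/6)$. By Greendlinger's Lemma, their normal closure $N$ in $P$ avoids the finite set given by Theorem~\ref{filling}. Let $M$ be the normal closure of $N$ in $G$. Then (i) holds, and $P_0\cong P/N\he G/M$. A cyclic free factor of $P_0$ is therefore a proper infinite hyperbolically embedded subgroup of $G/M$, which gives (ii).

Since $P=P_0*F(r_1,\dots,r_m)$, the group $N$ is free on the $P_0$-conjugates of the $r_i$. By Theorem~\ref{filling}, $M$ is then free on the elements $gr_ig^{-1}$, where $g$ runs over some transversal of $M$ in $G$. Attach $2$-cells along $r_1,\dots,r_m$ to the given complex $K$. The universal cover of the result is obtained from the cover $K_M$ of $K$ with fundamental group $M$ by attaching $2$-cells along a basis of $H_1(K_M)$. As $H_2(K_M)=H_2(M)=0$, it is a simply connected $2$-complex with trivial $H_2$, and so is contractible. This proves (iii).
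\end{proof}

\section{A Finitely Generated Example}

\subsection{A free group with bounded orbits}

We use presentations with generators $A*B$ and $\xi_{i,q}$, for $i\in\N$ and $q\in Q$, where $Q$ acts on the extra generators by $(\xi_{i,q})^p=\xi_{i,qp}$.

\begin{prop}
\label{ponzi}
There are a computable sequence of words $R_n$ and a computable sequence of integers $D_i$ such that the $Q$-group
\[
F=\langle\, A*B,\ \xi_{i,q}\ \mid\ R_n^{\,q}\quad(n\in\N,\ q\in Q)\,\rangle
\]
has the following properties.
\begin{enumerate}[(i)]
\item The presentation is aspherical, and $F=A*B*Z*E$, where $E$ is free and $Z=F(z_1,z_2)$ is fixed pointwise by $Q$.
\item Let $|\cdot|$ be word length with respect to $A\cup B\cup\{z_1,z_2\}^{\pm1}\cup E$. Then $|\xi_{i,q}|\le D_i$ for all $i$ and $q$.
\item Any two non-commuting elements of $Q$ act as transverse automorphisms.
\end{enumerate}
\end{prop}

\begin{rem}
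The factor $E$ is not $Q$-invariant. The point of (ii) is that $D_i$ does not depend on $q$.
\end{rem}

\begin{proof}
We add the generators two $Q$-orbits at a time, maintaining (i) and (ii). To begin, take generators $z_{j,q}$ for $j=1,2$, with relations $z_{j,\varphi q}=z_{j,q}$ and $z_{j,\psi q}=z_{j,q}$. Moving away from $1$ in the Cayley tree of $Q$, each relation defines one new generator. So this is an aspherical presentation of $A*B*Z$, and each $z_{j,q}=z_j$ has length one.

For the inductive step, suppose that we are given non-commuting $\alpha,\beta\in Q$ and words $x,y$ in the generators introduced so far. Since $A$ and $B$ are $Q$-invariant, (ii) allows us to compute an integer $k$ with $|x^q|+|y^q|\le k$ for all $q\in Q$. Add generators $u_q,v_q$ and relators
\begin{equation}
\label{relator}
u_{\alpha q}\;x^q\;u_q^{-1}\;v_q\;(y^q)^{-1}\;v_{\beta q}^{-1}\qquad(q\in Q).
\end{equation}
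These relators form one $Q$-orbit. The one with $q=1$ says that $u_1^\alpha xu_1^{-1}=v_1^\beta yv_1^{-1}$, so the $\alpha$-class of $x$ now meets the $\beta$-class of $y$. We will show that (i) still holds, for a larger $E$, and that all the new generators have length at most $2k+6$.

Each new generator occurs in exactly two of the relators \eqref{relator}. Form a graph with these relators as vertices and the new generators as edges. It joins $q$ to $\alpha q$ and to $\beta q$. Since $\alpha$ and $\beta$ freely generate a subgroup of $Q$, each component is a $4$-regular tree. In each component choose one edge, and add the corresponding generator to the basis of $E$. Then treat the vertices one at a time, moving away from the chosen edges.

When we reach a vertex, one of its four edges has already been written as an element of length at most $2k+6$, and the other three have not yet appeared. Up to cyclic permutation, the relator is therefore
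\[
\zeta_1c_1\,\zeta_2c_2\,\zeta_3c_3 ,
\]
where the $\zeta_j$ are these three generators or their inverses, and the $c_j$ lie in the group constructed so far, with $|c_1|,|c_2|\le k$ and $|c_3|\le3k+6$. Write $c_3^{-1}=d_1d_2d_3$ with $|d_j|\le k+2$. Replace $\zeta_1,\zeta_2$ by the new free generators $e_1=d_1^{-1}\zeta_1c_1$ and $e_2=d_2^{-1}e_1\zeta_2c_2$, and use the relator to eliminate $\zeta_3$. This gives
\[
\zeta_1=d_1e_1c_1^{-1},\qquad \zeta_2=e_1^{-1}d_2e_2c_2^{-1},\qquad\zeta_3=e_2^{-1}d_3 .
\]
Up to homotopy, we have taken the wedge of our complex with two circles. We add $e_1,e_2$ to the basis of $E$, which increases no lengths. Then $|\zeta_j|\le2k+4$, so the process can continue. This completes the inductive step.

To finish, list all quadruples $(\alpha,\beta,x,y)$ as above computably, in such a way that each involves only generators introduced at earlier steps, and apply the inductive step to each in turn. The union satisfies (i), (ii) and (iii).
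\end{proof}

\subsection{A small cancellation quotient}

The following definition lists what is needed for Section~\ref{section fp}.

\begin{defn}
\label{admissible}
A $Q$-group $G_0$ is \emph{admissible} if:
\begin{enumerate}[(i)]
\item as a $Q$-group, it is given by an aspherical presentation $\langle A*B\mid r_n^{\,q}\ (n\in\N,\ q\in Q)\rangle$, where $(r_n)$ is a computable sequence;
\item $A$ and $B$ embed in $G_0$;
\item there is a free subgroup $Z$ of rank two, fixed pointwise by $Q$, such that $Z\he(G_0,X)$ for some $X\supseteq A\cup B$.
\end{enumerate}
\end{defn}

\begin{prop}
\label{fg example}
There is an admissible $Q$-group on which any two non-commuting elements of $Q$ act as transverse automorphisms.
\end{prop}

\begin{proof}
Let $F$ and $D_i$ be as in Proposition~\ref{ponzi}, and put $l_i=D_i+2$. For $1\le j\le l_i$ let
\[
W_{i,j}=a^{k+1}b^{k+1}a^{k+2}b^{k+2}\cdots a^{k+50}b^{k+50},
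\]
where the numbers $k=k(i,j)$ are distinct positive multiples of $50$, chosen computably. Put $W_i=W_{i,1}\cdots W_{i,l_i}$, and define $G_0$ by adding to the presentation of $F$ the relations
\begin{equation}
\label{absorb xi}
\xi_{i,q}=W_i^{\,q}\qquad(i\in\N,\ q\in Q).
\end{equation}
These are permuted by $Q$, so the statement about transversality follows from Lemma~\ref{transverse}(i). Using \eqref{absorb xi} to eliminate the $\xi_{i,q}$ gives a presentation of the form required in Definition~\ref{admissible}(i), with the same homotopy type.

To see that it is aspherical, and to prove the other two conditions, we use a different presentation. For each pair $(i,q)$, write $\xi_{i,q}=s_1\cdots s_{l_i}$ in $F$, where each $s_j$ lies in $A\cup B\cup\{z_1,z_2\}^{\pm1}\cup E$ and $s_1=s_{l_i}=1$. Introduce new generators $\rho_1,\dots,\rho_{l_i-1}$, which depend on $(i,q)$, put $\rho_0=\rho_{l_i}=1$, and replace \eqref{absorb xi} by the relators
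\begin{equation}
\label{ladder}
\rho_{j-1}^{-1}\,s_j\,\rho_j\,(W_{i,j}^{\,q})^{-1}\qquad(1\le j\le l_i).
\end{equation}
The first $l_i-1$ of these define the $\rho_j$, and the last then becomes \eqref{absorb xi}. Let $E'$ be the free group on all the new generators. Then $G_0$ is the quotient of the free group
\[
F'=A*B*Z*E*E'
\]
by the relators \eqref{ladder}. The presentation complex of $F$ is homotopy equivalent to a graph, so by Observation~\ref{asph}(i) our two presentations of $G_0$ have the same homotopy type.

Consider a relator \eqref{ladder} as a cyclic word in this free product of five factors. It has $100$ consecutive syllables coming from $W_{i,j}^{\,q}$, which we call \emph{marked}, and between one and three others. A syllable from $A$ is adjacent to a syllable from $B$ only if both are marked. By Observation~\ref{free family}, a marked syllable determines the relator in which it is marked, its position there, and the direction in which the relator is read.

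Suppose that a piece has at least nine syllables. Then seven consecutive ones are whole syllables in both occurrences of the piece. Among these, two adjacent ones are marked in the first occurrence, and hence also in the second. So the two occurrences are the same, which is a contradiction. Thus pieces have at most eight syllables, and the relators satisfy $C'(1/6)$ over the free product \cite[V.9]{LS}.

The same argument applies when the relators are written in free bases of the five factors: a piece meets at most eight syllables. So they also satisfy the classical condition $C(6)$. There are no proper powers or repeated relators, so the presentation is aspherical by Observation~\ref{asph}(iii).

By \cite[V, Theorem 9.3]{LS}, the five factors embed in $G_0$, and the normal form of any non-trivial element of the kernel of $F'\to G_0$ contains more than half of a cyclic permutation of a relator or its inverse. Let $X=A\cup B\cup E\cup E'$, and present $G_0$ over $X\sqcup Z$ by the multiplication tables of $A,B,E,E'$ and the relators \eqref{ladder}. These have bounded length, and the only letters from $Z$ that they involve are $z_1^{\pm1},z_2^{\pm1}$. Every non-empty word which is trivial in $G_0$ can be shortened using at most one of them. Hence $Z\he(G_0,X)$ by Theorem~\ref{criteria}(i).
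\end{proof}

\section{Finitely Presented Quotients}
\label{section fp}

In this section we show that every admissible $Q$-group has a $Q$-invariant acylindrically hyperbolic quotient with a finite aspherical presentation. We fix an admissible $G_0$, with $r_n$, $Z$ and $X$ as in Definition~\ref{admissible}, and build a chain of $Q$-groups
\[
G_0\le G_1\le G_2\le G_3\le G_4 .
\]
Lemma~\ref{he to projection} gives a projection $G_0\to Z$ for which $X$ is small, and we will extend it along the chain.

\subsection{Cutting relators into squares}

Write $r_n=s_1s_2\cdots s_l$, where $l=l(n)\ge2$, with $s_i\in A$ for odd $i$ and $s_i\in B$ for even $i$. Some $s_i$ may be trivial. Let $K_0$ be the presentation complex of $G_0$. We regard the $2$-cell of $r_n^{\,q}$ as a copy $\Delta_{n,q}$ of $[0,l]^2$, divided into unit squares. The edge $[i-1,i]\times\{0\}$ is attached along $s_i^{\,q}$, and the other three sides of $\Delta_{n,q}$ are sent to the base point. A vertex or edge of $\Delta_{n,q}$ is \emph{inner} if it is not contained in the boundary. Every inner edge has an inner endpoint and borders two squares.

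Let $K_1$ be obtained from $K_0$ by identifying all inner vertices with the base point, and let $G_1=\pi_1(K_1)$. Then $K_1$ is the complex of a presentation with generators $A*B$ and the inner edges, and with one relator for each square. An element $p\in Q$ acts on this presentation, taking $\Delta_{n,q}$ to $\Delta_{n,qp}$, so $G_1$ is a $Q$-group.

Up to homotopy, $K_1$ is the wedge of $K_0$ with one circle for each inner vertex, so it is aspherical. For a vertex $\nu$ of $\Delta_{n,q}$, let $g_\nu\in G_1$ be represented by a path in $\Delta_{n,q}$ from $(0,0)$ to $\nu$. Then $g_\nu\in G_0$ if $\nu$ is not inner, an edge from $\mu$ to $\nu$ represents $g_\mu^{-1}g_\nu$, and
\[
G_1=G_0*F(g_\nu:\nu\text{ inner}).
\]

\begin{defn}
Two squares, or two inner edges, in any of the $\Delta_{n,q}$ have the same \emph{colour} if they differ by a translation in $(2\Z)^2$ as subsets of $\R^2$. There are four colours of squares and eight colours of edges.

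For an edge colour $c$, let $E_c\le G_1$ be generated by the edges of colour $c$.

For a square colour $f$, let $C_f$ be $A$ if $f$ is the colour of $[0,1]^2$, be $B$ if $f$ is the colour of $[1,2]\times[0,1]$, and be trivial otherwise. Let $J_f$ be the subcomplex of $K_1$ consisting of the rose of $C_f$ and the squares of colour $f$ with their sides.
\end{defn}

Distinct squares of the same colour have no vertex in common in the discs $\Delta_{n,q}$, and the same holds for edges. We write $c\prec f$ if $c$ is one of the four colours of the sides of a square of colour $f$. In that case \emph{every} edge of colour $c$ lies in $J_f$. The edges of colour $c$ freely generate $E_c$, since each of them can replace $g_\nu$, for one of its inner endpoints $\nu$, in the above decomposition of $G_1$.

The next Lemma is where negative curvature is used.

\begin{lemma}
\label{squares}
Each $J_f$ is aspherical and $\pi_1$-injective in $K_1$. The projection extends to $G_1$ in such a way that the four subgroups $\pi_1(J_f)$ are small.
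\end{lemma}

\begin{proof}
Fix $f$. In each square of colour $f$ choose a \emph{base} vertex, which is not inner if this is possible. Call the remaining inner vertices of these squares \emph{free}. For a free vertex $\nu$, in a square with base vertex $\mu$, put $\eta_\nu=g_\mu^{-1}g_\nu$.

A square with $k$ inner sides has $k-1$ free vertices, and its other sides represent elements of $C_f$. Collapsing each square through one of its inner sides shows that $J_f$ is homotopy equivalent to a graph, and that
\[
\pi_1(J_f)=C_f*F(\eta_\nu:\nu\text{ free}).
\]
In the decomposition of $G_1$ we may replace $g_\nu$ by $\eta_\nu$ for every free $\nu$. Since $C_f$ embeds in $G_0$, it follows that $\pi_1(J_f)$ embeds in $G_1$.

We now choose the projection, independently of $f$. The graph $\Lambda=\cay(G_0,X\cup\{z_1,z_2\}^{\pm1})$ is hyperbolic, by Lemma~\ref{he facts}(i) applied to the trivial subgroup of $Z$. Bounded subsets of $\Lambda$ are small, because $\|\cdot\|$ is subadditive and bounded on the generators.

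Consider one disc $\Delta_{n,q}=[0,l]^2$. The elements $g_{(i,0)}$ form a loop of length at most $l$ in $\Lambda$, based at $1$, because $A\cup B\subseteq X$. Let $\gamma_i$ be a unit speed geodesic from $g_{(i,0)}$ to $1$, which stays at $1$ after arriving there, and put $m_{(i,j)}=\gamma_i(j)$. Then $m_\nu=g_\nu$ whenever $\nu$ is not inner. In a hyperbolic graph, geodesics with adjacent initial points and the same terminal point fellow travel synchronously. So there is a constant $\lambda$, \emph{independent of $n$ and $q$}, such that $m_\mu^{-1}m_\nu$ has length at most $\lambda$ in $\Lambda$ whenever $\mu$ and $\nu$ lie in a common square.

Put $t_\nu=m_\nu^{-1}g_\nu$, so that $t_\nu=1$ if $\nu$ is not inner, and
\begin{equation}
\label{splitting}
G_1=G_0*F(t_\nu:\nu\text{ inner}).
\end{equation}
Extend the projection by applying Lemma~\ref{extension} to this splitting. By part (ii) of that Lemma, it is enough to show that the $G_0$-syllables of elements of $\pi_1(J_f)$, with respect to \eqref{splitting}, have bounded length in $\Lambda$.

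We have $\eta_\nu=t_\mu^{-1}k_\nu t_\nu$, where $k_\nu=m_\mu^{-1}m_\nu$ has length at most $\lambda$. Substitute this into a reduced word of $C_f*F(\eta_\nu)$. The letters $t_\nu^{\pm1}$ with $\nu$ free cut the result into blocks of the form
\[
y\,h\,y',\qquad y\in\{1,\ k_\nu^{-1}t_\mu\},\quad h\in C_f,\quad y'\in\{1,\ t_{\mu'}^{-1}k_{\nu'}\}.
\]
If the letters on the two sides of a block are mutually inverse, then the block is a conjugate of $h$, and $h\ne1$ because the original word was reduced. Since no base vertex is free, none of these letters cancel. Hence every $G_0$-syllable of the normal form comes from a single block, and so has length at most $2\lambda+1$.
\end{proof}

\subsection{Finitely many generators}

List the inner edges of the discs $\Delta_{n,1}$ computably as $e_1,e_2,\dots$, so that every inner edge is $e_k^{\,q}$ for a unique $k$ and $q$. For each edge colour $c$ take a new copy $A_c$ of the $Q$-group $A$. By Observation~\ref{free family}, the formula
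\begin{equation}
\label{code}
e_k^{\,q}\mapsto(a^{-k}a'a^k)^q
\end{equation}
defines a $Q$-equivariant embedding $E_c\to A_c$. Let $G_2$ be the $Q$-group obtained from $G_1$ by amalgamating with $A_c$ along $E_c$, for each of the eight colours in turn.

The group $G_2$ has a presentation with the finitely many generators of $A$, $B$ and the $A_c$. Its relators are the squares, rewritten using \eqref{code}. Let $K_2$ be its presentation complex. For a square colour $f$, let $F_f$ be the free product of $C_f$ and the four groups $A_c$ with $c\prec f$. Let $J'_f\subseteq K_2$ consist of the rose of $F_f$ and the squares of colour $f$, and put $L_f=\pi_1(J'_f)$.

\begin{lemma}
\label{Lf}
The complexes $K_2$ and $J'_f$ are aspherical, and each $L_f$ embeds in $G_2$ as a $Q$-invariant subgroup. The projection extends to $G_2$ in such a way that each $L_f$ is small.
\end{lemma}

\begin{proof}
Up to homotopy, $K_2$ is obtained from $K_1$ by attaching the mapping cylinders of the eight maps of roses given by \eqref{code}. In the same way, $J'_f$ is obtained from $J_f$ by attaching the four of these with $c\prec f$. So both are aspherical by Observation~\ref{asph}(ii). Invariance under $Q$ is clear.

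If $c\prec f$ then $E_c\le\pi_1(J_f)$. In particular each $E_c$ is small, by Lemma~\ref{squares}. Apply Lemma~\ref{extension} to the eight amalgams in turn, using part (iii) when $c\prec f$ and part (i) otherwise. This shows that $L_f$ embeds and is small.
\end{proof}

\subsection{Finitely many relators}

\begin{lemma}
\label{Uf}
For each $f$ there is a $Q$-equivariant embedding of $L_f$ in a $Q$-group $U_f$ such that:
\begin{enumerate}[(i)]
\item $U_f$ has a finite aspherical presentation;
\item $U_f$ is generated by the images of finitely many $Q$-equivariant embeddings $A\to U_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The semi-direct product $F_f\rtimes Q$ has its standard finite presentation, which is aspherical by Observation~\ref{asph}(ii). Adding the relators given by the squares of colour $f$ in the discs $\Delta_{n,1}$ gives a presentation of $L_f\rtimes Q$. Its set of relators is recursive, since each square relator has a syllable $a^{-k}a'a^k$, from which one can compute the edge $e_k$ and the adjacent squares.

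This presentation is aspherical. Indeed, consider the cover of its complex corresponding to $L_f$. The part lying over the complex of $F_f\rtimes Q$ is aspherical with fundamental group $F_f$, so it is homotopy equivalent to a rose. The remaining $2$-cells are attached along the $Q$-translates of the added relators, one for each square of colour $f$. So the cover is homotopy equivalent to $J'_f$.

By Theorem~\ref{sapir}, $L_f\rtimes Q$ embeds in a group $V$ with a finite aspherical presentation. Put $U_f=V*F(w,w')$, and let $Q$ act on $U_f$ by conjugation by the subgroup $Q\le L_f\rtimes Q$. This extends the action on $L_f$, and (i) holds.

For $v\in V$, define $\iota_v\colon A\to U_f$ by sending $Q\le A$ identically to this subgroup, $a$ to $wv$ and $a'$ to $w'$. It is injective, because $U_f=V*F(wv,w')$. It is equivariant, because $Q$ acts by conjugation on both sides. Letting $v$ run over $1$ and a finite generating set of $V$ gives (ii).
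\end{proof}

Let $G_3$ be the $Q$-group obtained from $G_2$ by amalgamating with $U_f$ along $L_f$, for each of the four colours in turn.

\begin{lemma}
\label{G3}
The group $G_3$ is the fundamental group of a finite aspherical $2$-complex, and is generated by the $U_f$. The projection extends to $G_3$ in such a way that each $U_f$ is small.
\end{lemma}

\begin{proof}
Each of $A$, $B$ and the $A_c$ lies in some $L_f$, so the $U_f$ generate $G_3$. The last statement follows from Lemmas~\ref{Lf} and~\ref{extension}.

Realise $L_f\to U_f$ by a cellular map from $J'_f$ to a finite aspherical $2$-complex, and attach the four mapping cylinders to $K_2$. By Lemma~\ref{Lf} and Observation~\ref{asph}(ii), the result is an aspherical $3$-complex with fundamental group $G_3$.

Every $2$-cell $\sigma$ of $K_2$ lies in exactly one $J'_f$. It is therefore a free face of the $3$-cell $\sigma\times[0,1]$ in the corresponding mapping cylinder. Collapse all these $3$-cells through their free faces. What remains is the finite graph $K_2^{(1)}$, together with the mapping cylinders of four maps from finite graphs to finite $2$-complexes. This is a finite $2$-complex.
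\end{proof}

\begin{thm}
\label{engine}
Let $G_0$ be an admissible $Q$-group. Then there is a $Q$-equivariant surjection from $G_0$ onto an acylindrically hyperbolic $Q$-group which is the fundamental group of a finite aspherical $2$-complex.
\end{thm}

\begin{proof}
Let $\iota_1,\dots,\iota_m\colon A\to G_3$ be the embeddings given by Lemma~\ref{Uf}(ii), for all four colours. Their images generate $G_3$ and are small, by Lemma~\ref{G3}. The original subgroup $A\le G_0$ is also small. Form the multiple HNN extension
\[
G_4=\langle\, G_3,\tau_1,\dots,\tau_m\ \mid\ \tau_i^{-1}g\tau_i=\iota_i(g)\quad(g\in A)\,\rangle .
\]
Since the $\iota_i$ are equivariant, the action of $Q$ extends to $G_4$ with each $\tau_i$ \emph{fixed}. Moreover, $G_4$ is generated by $G_0$ and the $\tau_i$.

As $A$ is free of finite rank, $G_4$ is the fundamental group of a finite aspherical $2$-complex. The projection extends to $G_4$ by Lemma~\ref{extension}, so $Z\he G_4$ by Lemma~\ref{projection to he}.

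Let $M$ be the normal subgroup of $G_4$ given by Proposition~\ref{absorb}. It is normally generated by elements of $\langle Z,\tau_1,\dots,\tau_m\rangle$, which are fixed by $Q$, so $G_4/M$ is a $Q$-group. Each $\tau_i$ lies in $ZM\subseteq G_0M$, so $G_0\to G_4/M$ is surjective. The remaining properties are parts (ii) and (iii) of Proposition~\ref{absorb}.
\end{proof}

\section{Automorphism Groups and Quasimorphisms}

\subsection{Proofs of the main results}

\mainthm

\begin{proof}
Apply Theorem~\ref{engine} to the group of Proposition~\ref{fg example}, and let $G$ be the resulting quotient. By Lemma~\ref{transverse}(i), non-commuting elements of $Q$ act on $G$ as transverse automorphisms.

The elements of $Q$ which act as inner automorphisms form a normal subgroup. It is abelian by Lemma~\ref{transverse}(iii), and hence trivial. So $Q$ embeds in $\aut(G)$ and meets $\inn(G)$ trivially.
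\end{proof}

\genevois

\begin{proof}
A finite index subgroup of $\aut(G)$ contains $\varphi^n$ and $\psi^n$ for some $n\geq1$. These are transverse, so (i) follows from Lemma~\ref{transverse}(ii).

By \cite[Theorem E]{FW}, if $\inn(G)$ is infinite and $\aut(G)$ is acylindrically hyperbolic, then $G$ has non-zero $\aut$-invariant homogeneous quasimorphisms. An acylindrically hyperbolic group is infinite and has finite centre, so $\inn(G)$ is infinite. Hence (ii) follows from (i).
\end{proof}

\undecidable

\begin{proof}
We use the reduction by which \cite{FIMSW} treats property $R_\infty$, with $G$ in place of $\Z$. From a finite presentation of a group $H$ we can write down a finite presentation of $G*H$, and this group is always acylindrically hyperbolic.

If $H$ is trivial, then $G*H$ has neither property, by Corollary~\ref{cor genevois}. Otherwise it is a finitely generated group with infinitely many ends. Its automorphism group is then acylindrically hyperbolic by \cite[Theorem 1.1]{GH}, and it has non-zero $\aut$-invariant homogeneous quasimorphisms by \cite[Theorem E]{FW}. An algorithm for either property would therefore recognise the trivial group, contradicting the Adian--Rabin Theorem \cite[IV, Theorem 4.1]{LS}.
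\end{proof}

\end{document}
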